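\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\h}{\mathfrak h}
\newcommand{\rb}{\overline\rho}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\ad}{\mathrm{ad}^0}
\newcommand{\Fr}{\mathrm{Frob}}
\newcommand{\tr}{\mathrm{tr}}

\begin{document}
\title[Bessel periods modulo a prime]{Bessel periods for $GSp(4)\times GL(2)$ and their non-vanishing modulo a prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a genus 2 Siegel cusp form of full level and even weight $k$, and let $\ell>2k$ be a prime. We prove that, unless $F$ is congruent to a Maass lift, \emph{every} imaginary quadratic field unramified at $\ell$ carries a Fourier coefficient of $F$ that is non-zero modulo $\ell$. For eigenforms we deduce analogues of Vatsal's theorems for the Bessel periods, which are square roots of central $L$-values for $GSp(4)\times GL(2)$. After allowing a fixed auxiliary conductor, a positive proportion of the periods in an anticyclotomic tower are $\ell$-adic units, and the anticyclotomic $\ell$-adic measure of an ordinary form has $\mu$-invariant zero. The method is to apply Taylor--Wiles patching to the Fourier--Jacobi coefficients of the fixed form $F$.
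\end{abstract}
\maketitle

\section*{Introduction}
An integral representation gives information about an $L$-function only when the period to which it unfolds is non-zero. For the degree eight $L$-function of $GSp(4)\times GL(2)$ the period is a Bessel period, a finite sum of Fourier coefficients of a Siegel form whose discriminants belong to one imaginary quadratic field $K$. For this reason the special value theorems of Furusawa~\cite{fur} and Saha~\cite{sah1} assume that a suitable Fourier coefficient does not vanish.

For algebraicity, any non-zero period will do. Questions about congruences and Iwasawa theory ask for more: the period should be a unit at a given prime, and one wants to choose $K$. In this paper we show that both demands can be met at once.

Let $F=\sum_{S>0}a(S)e(\tr(SZ))$ be a cusp form of even weight $k$ for $Sp(4,\Z)$. Fix a prime $\ell>2k$ and an isomorphism $\C\simeq\overline\Q_\ell$. We assume that the $a(S)$ lie in the ring of integers $\OO$ of a finite extension of $\Q_\ell$, with uniformizer $\varpi$, and that
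\begin{equation}\tag{$*$}\label{e:hyp}
F\text{ is not congruent modulo }\varpi\text{ to a form in the Maass space.}
\end{equation}
A primitively normalized eigenform that is not a Saito--Kurokawa lift satisfies~\eqref{e:hyp} for almost all $\ell$, and does so whenever its residual Galois representation is irreducible. Let $K$ be any imaginary quadratic field whose discriminant $-d$ is prime to $\ell$, and let $\chi$ be its quadratic character.

\medskip\noindent\textbf{Theorem A.} \emph{For every prime $c$ in a set of positive density, there is a primitive matrix $S$ of discriminant $-dc^2$ with $a(S)\not\equiv0\pmod\varpi$.}
\medskip

Thus, up to Maass lifts, a cusp form modulo $\ell$ is determined by its coefficients in a single square class of discriminants. Such a class has density zero and cannot be isolated by twisting. Some hypothesis like~\eqref{e:hyp} is necessary. Igusa's form of weight $10$ has coefficient $-253$ at discriminant $-19$, and so all its coefficients belonging to $\Q(\sqrt{-19})$ are divisible by $23$.

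Now let $F$ be a Hecke eigenform, with automorphic representation $\pi$. Write $\Cl(c)$ for the class group of discriminant $-dc^2$, and put $\Cl(cp^\infty)=\varprojlim\Cl(cp^n)$ for a prime $p\nmid c$. For a finite order character $\Lambda$ of this group, let $n(\Lambda)$ be the least $n$ such that $\Lambda$ factors through $\Cl(cp^n)$, and define the Bessel period
$$R(F,\Lambda)=\sum_{S\in\Cl(cp^{n(\Lambda)})}\Lambda(S)a(S).$$
Furusawa and Morimoto~\cite[Theorems 1.1, 1.2]{fm} proved that $|R(F,\Lambda)|^2/\langle F,F\rangle$ equals $L(\frac12,\pi\times\mathcal{AI}(\Lambda))/L(1,\pi,\mathrm{Ad})$ times elementary and local factors. So a non-zero period gives a non-zero central value of a degree eight $L$-function.

\medskip\noindent\textbf{Theorem B.} \emph{Let $p\ne\ell$ be a prime, and suppose that $\ell$ divides neither $p-\chi(p)$ nor the class number of $K$. Then there is a square-free $c$, with at most two prime factors, such that the characters $\Lambda$ of $\Cl(cp^\infty)$ for which $R(F,\Lambda)$ is an $\ell$-adic unit have positive lower density when ordered by $n(\Lambda)$.}
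\medskip

For $p=\ell$ we say that $F$ is \emph{Klingen ordinary} if its eigenvalue for the operator $T'(\ell)$ of~\eqref{e:T2} is a unit.

\medskip\noindent\textbf{Theorem C.} \emph{Suppose that $F$ is Klingen ordinary. There is $\alpha\in\OO^\times$, and for each $c$ prime to $\ell$ there is $\theta_c\in\OO[[\Cl(c\ell^\infty)]]$, such that $\Lambda(\theta_c)=\alpha^{-n(\Lambda)}R(F,\Lambda)$ whenever $n(\Lambda)\ge1$. For every prime $c$ in a set of positive density, $\theta_c$ is not divisible by $\varpi$; that is, its $\mu$-invariant is zero.}
\medskip

Let us compare these statements with earlier work. Saha~\cite{sah2} and Saha--Schmidt~\cite{ss} found non-zero fundamental Fourier coefficients in characteristic zero, and B\"ocherer--Das~\cite{bd} gave versions modulo sufficiently large primes. In these results the field $K$ cannot be prescribed. Theorems B and C are modelled on Vatsal's theorems~\cite{vat} for $GL(2)$. Hsieh and Namikawa~\cite{hn} proved non-vanishing modulo $\ell$ for Yoshida lifts, whose Bessel periods are products of toric periods on quaternion algebras. Measures like $\theta_c$ were constructed by Hsieh and Yamana~\cite{hy}; what is new in Theorem C is its last sentence. We know of no previous result of these kinds for forms that are not lifts.

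Vatsal's proof uses the equidistribution of CM points, which has no evident counterpart for Fourier coefficients. We argue differently. The Fourier--Jacobi coefficients of $F$ are sums of Jacobi eigenforms, indexed by elliptic newforms $g$ of weight $2k-2$. The contribution of $g$ at discriminant $-d$ is the product of a Fourier--Jacobi period (see~\cite{ppss}) and a square root of $L(k-1,g\otimes\chi)$. We keep $F$ fixed and let $g$ move in a Taylor--Wiles system~\cite{tw}. Each factor is shown to be generically non-zero modulo $\varpi$. The patched ring modulo $\varpi$ is a domain, so their product is non-zero too.

The deepest result that we quote is Kato's main conjecture for $g\otimes\chi$, which we take from the preprint of Fouquet and Wan~\cite{fw}; see Subsection~\ref{s:bk}. Our theorems stop short of Vatsal's in that we cannot take $c=1$, and we obtain a positive proportion of the characters rather than almost all. We also treat only full level.

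\subsection*{Notation}
\begin{itemize}
\item $\kappa=\OO/\varpi$, and $v$ is the valuation on $\overline\Q_\ell$ with $v(\varpi)=1$. Congruences between Fourier coefficients or modular forms are modulo $\varpi$. We may enlarge $\OO$ finitely many times. Note that $k\ge10$, so $\ell\ge23$.
\item $[M,r,n]$ is the form $Mx^2+rxy+ny^2$, identified with its matrix. A Fourier coefficient at a non-integral form is zero.
\item $\omega$ is the cyclotomic character modulo $\ell$, and $\chi_D$ is the quadratic character of discriminant $D$. For a finite set of primes $\Sigma$, $G_\Sigma$ is the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$ and $\infty$.
\item For a newform $g$ of weight $2k-2$ and trivial character, $\rho_g$ is its $\ell$-adic representation, normalized by $\tr\rho_g(\Fr_q)=q^{2-k}a_q(g)$. Its determinant is the cyclotomic character.
\end{itemize}

\section{Preliminaries}

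\subsection{Jacobi forms}
Let $J_M$ be the space of Jacobi cusp forms of weight $k$ and index $M$~\cite{ez}. We denote the coefficient of $e(n\tau+rz)$ in $\phi\in J_M$ by $\phi[M,r,n]$, or by $\phi(D,r)$ with $D=r^2-4Mn$. It depends only on $D$ and on $\pm r$ modulo $2M$. The Fourier--Jacobi coefficient $\phi_M=\phi_M(F)$ is given by $\phi_M[M,r,n]=a([M,r,n])$.

For a prime $q\nmid M$ the Hecke operator $T_q$ acts by
\begin{equation}\label{e:TJ}
T_q\phi(D,r)=\phi(q^2D,qr)+\left(\tfrac Dq\right)q^{k-2}\phi(D,r)+q^{2k-3}\phi(D/q^2,r'),
\end{equation}
where $qr'\equiv r\pmod{2M}$ and $r'^2\equiv D/q^2\pmod{4M}$. For any prime $q$ there are operators that change the index:
\begin{align*}
U_q\phi[Mq^2,r,n]&=\phi[M,r/q,n],\\
V_q\phi[Mq,r,n]&=\phi[M,r,nq]+q^{k-1}\phi[M,r/q,n/q],\\
U_q^*\phi[M,r,n]&=\sum_{j\bmod q}\phi[Mq^2,(r+2Mj)q,n+rj+Mj^2],\\
V_q^*\phi[M,r,n]&=\phi[Mq,rq,nq]+q^{k-2}\sum_{j\bmod q}\phi[Mq,r+2Mj,(n+rj+Mj^2)/q].
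\end{align*}
The last two are multiples of the adjoints of the first two (compare~\cite{ks}). Operators attached to different primes commute. We use the following two theorems.

\smallskip\noindent(J1) (Skoruppa--Zagier~\cite{sz}.) The newforms in $J_M$ correspond bijectively, up to scalars and with the same Hecke eigenvalues, to the newforms $g\in S_{2k-2}(\Gamma_0(M))$ of root number $-1$. We write $\psi_g$ for the form corresponding to $g$. The space $J_M$ is the direct sum of the images of the newspaces of index $M/l^2l'$ under the operators $U_lV_{l'}$ of~\cite{ez}. Here $V_{q^2}=V_q^2-q^{k-1}U_q$.

\smallskip\noindent(J2) (Gross--Kohnen--Zagier~\cite[II.4]{gkz}.) For such a $g$ there is $C_g\neq0$ with
$$\psi_g(D,r)^2=C_g\,|D|^{k-3/2}L(k-1,g\otimes\chi_D)$$
for all fundamental $D<0$ prime to $M$ and all $r$ with $r^2\equiv D\pmod{4M}$.

\subsection{Hecke operators}
Let $\xi$ run over the $q+1$ sublattices of index $q$ in $\Z^2$, and let $\iota(S)$ be the number of isotropic lines of $S$ modulo $q$. The Siegel Hecke algebra at $q$ contains operators $T(q)$, $T'(q)$ that replace $a(S)$ by
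\begin{gather}
a(qS)+q^{k-2}\sum_\xi a(S[\xi]/q)+q^{2k-3}a(S/q),\label{e:T1}\\
\sum_\xi a(S[\xi])+q^{k-2}(\iota(S)-1)a(S)+q^{2k-3}\sum_\xi a(S[\xi]/q^2)\label{e:T2}
\end{gather}
respectively; see~\cite{hw}. An eigenform with eigenvalues $\lambda,\lambda'$ has spinor polynomial $X^4-\lambda X^3+(q^{k-2}\lambda'+q^{2k-3})X^2-\cdots$. For $q\ne\ell$ this is the characteristic polynomial of $\Fr_q$ in an $\ell$-adic representation unramified outside $\ell$~\cite{wei}. Apply this to a basis of eigenforms of weight $k$. By continuity there is a finite Galois extension $L_F\supset\Q(\mu_\ell)$ of $\Q$, unramified outside $\ell$, such that
\begin{equation}\label{e:LF}
F|T(q)\equiv4F,\qquad F|T'(q)\equiv5F\qquad\text{if $q$ splits completely in }L_F.
\end{equation}

For an odd prime $q\nmid M$ put $\beta_q=q^{k-1}+q^{k-2}$ and define
$$P_q=V_q^*V_q^*-q^{-1}(T_q+\beta_q)U_q^*:J_{Mq^2}\longrightarrow J_M.$$

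\begin{lemma}\label{l:P}
On $J_M$ we have $V_q^*V_q=T_q+\beta_q$, $P_qU_q=0$ and
$$P_qV_q^2=q^{k-2}(q-1)(T_q+\beta_q).$$
If $q$ splits completely in $L_F$, then $P_q\phi_{Mq^2}\equiv(T_q-2)^2\phi_M$.
\end{lemma}
\begin{proof}
Drop the subscript $q$. The identities $V^*V=T+\beta$, $V^*U=V$ and $U^*U=q$ on $J_M$, and $U^*V=qV^*$ on $J_{Mq}$, follow by substituting the definitions. We also have $V^*V^2\psi=V(T+2q^{k-1})\psi$ for $\psi\in J_M$. To see this, evaluate at a form $[Mq,r,n]$ of discriminant $D$, and let $c_i$ be the corresponding coefficient of $\psi$ at $q^{2i}D$. Both sides equal
$$\begin{cases}c_1+(2q^{k-1}+q^{k-2})c_0&\text{if }q\nmid r,\\
c_1+2q^{k-1}c_0&\text{if }q\mid r,\ q\nmid n,\\
c_1+3q^{k-1}c_0+q^{2k-3}\bigl(2q+1+(\frac{D/q^2}{q})\bigr)c_{-1}+q^{3k-4}c_{-2}&\text{if }q\mid r,\ q\mid n.\end{cases}$$
These identities give the formulas for $PU$ and $PV^2$.

Next, \eqref{e:T1} and~\eqref{e:T2} say that $\phi_N(F|T(q))=V^*\phi_{Nq}+q^{k-2}V\phi_{N/q}$ for all $N$, and that $\phi_M(F|T'(q))=U^*\phi_{Mq^2}+T\phi_M$. Hence
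$$P\phi_{Mq^2}=\phi_M(F|T(q)^2)-(T+\beta)\bigl(q^{k-2}\phi_M+q^{-1}\phi_M(F|T'(q))-q^{-1}T\phi_M\bigr).$$
By~\eqref{e:LF} this is congruent to $(16+(T+2)(T-6))\phi_M=(T-2)^2\phi_M$.
\end{proof}

\subsection{Some non-zero coefficients}
The next two lemmas are versions modulo $\ell$ of familiar facts; compare~\cite{zag,bru,bd}.

\begin{lemma}\label{l:sieve}
Let $u=\sum u_ne(n\tau)\not\equiv0$ be a cusp form on $\Gamma_1(N)$ with coefficients in $\OO$, where $\ell\nmid N$, of weight $w\in\frac12\Z$ with $2w<\ell$. If $N'$ is prime to $N$, then $u_n\not\equiv0$ for some $n$ prime to $N'$.
\end{lemma}
\begin{proof}
Let $q\nmid N$ be a prime and suppose that $u_n\equiv0$ whenever $q\nmid n$. Then $u^2$ is a non-zero cusp form modulo $\ell$ of integral weight less than $\ell$ with the same property. If $q=\ell$, its filtration is divisible by $\ell$~\cite{katz}, which is absurd. If $q\ne\ell$, view it in the smooth $SL_2(\Q_q)$-module of forms modulo $\ell$ of level $Nq^\infty$. It is fixed by the maximal subgroup $SL_2(\Z_q)$ and by translation by $1/q$. It is therefore fixed by all translations by $q^{-j}$, so its expansion is constant, which is again absurd.

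Thus deleting the terms with $q\mid n$ leaves a non-zero form modulo $\varpi$, of level $Nq^2$. Do this for each $q\mid N'$ in turn, treating $\ell$ last.
\end{proof}

\begin{lemma}\label{l:prim}
\begin{enumerate}
\item A Siegel cusp form $G\not\equiv0$ of weight $k$ and full level has a unit coefficient at some primitive matrix.
\item Let $m\nmid2\ell$ be a prime, $\phi\in J_m$ a form over $\OO$ with $\phi\not\equiv0$, and $N'$ a positive integer. Then $\phi(D,1)\not\equiv0$ for some $D\equiv1\pmod{4m}$ prime to $N'$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose $M$ with $\phi=\phi_M(G)\not\equiv0$. If $\zeta$ is a root of unity of large prime order $N\nmid M\ell$, then $\sum_{n,r}\phi[M,r,n]\zeta^re(n\tau)$ is non-zero modulo $\varpi$. It is a cusp form of weight $k$ on $\Gamma_1(N^2)$~\cite[Theorem 1.3]{ez}. By Lemma~\ref{l:sieve}, some $\phi[M,r,n]$ with $n$ prime to $M$ is a unit.

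(2) Put $h_r=\sum_D\phi(D,r)e(|D|\tau/4m)$. These are forms of weight $k-\frac12$, of level divisible only by $2$ and $m$. The substitution $\tau\mapsto-1/\tau$ takes $h_1$ to a unit multiple of $\sum_{r\bmod2m}e(r/2m)h_r$~\cite[\S5]{ez}. If $h_1\equiv0$, the $q$-expansion principle applied to $(h_1/\varpi)^2$ shows that this sum is $\equiv0$. Now $h_r=h_{-r}$, different pairs $\pm r$ have disjoint sets of exponents, and $e(r/2m)+e(-r/2m)$ is an $\ell$-adic unit. So every $h_r\equiv0$, a contradiction. Apply Lemma~\ref{l:sieve} to $h_1(4m\tau)$ and the part of $N'$ prime to $2m$.
\end{proof}

\subsection{Central values and Selmer groups}\label{s:bk}
Fouquet and Wan~\cite[Theorem 1.1]{fw} prove Kato's main conjecture~\cite[Conjecture 12.10]{kato} for an eigenform on $\Gamma_0(N)$ under three hypotheses on its residual representation $\rb$.
\begin{itemize}
\item $\rb$ is absolutely irreducible.
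\item Its semisimplification at $\ell$ is not of the form $\nu\oplus\nu$ or $\nu\oplus\nu\omega$.
\item For some $m\,\|\,N$ with $m\neq\ell$, the inertia group at $m$ fixes exactly a line and the decomposition group fixes no non-zero vector.
\end{itemize}
In our application the local component at $m$ is the non-split Steinberg representation, as in their work. For non-ordinary forms see also~\cite{clw}. We need the resulting case of the Bloch--Kato formula.

\begin{theorem}[Kato, Fouquet--Wan]\label{t:bk}
Let $g$ be a newform of weight $2k-2$ on $\Gamma_0(N)$, with $\ell\nmid N$. Suppose that $\rb_g$ is irreducible, that $H^0(\Q_q,\rb_g)=0$ for all $q\mid N$, and that $\rb_g$ is ramified at a prime $m\,\|\,N$ with $a_m(g)=-m^{k-2}$. Then there is $\Omega_g\ne0$ with the following property. Let $D<0$ be a fundamental discriminant prime to $\ell$, with $\chi_D(q)=1$ for all $q\mid N$. Then
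$$\mathcal L(g,D)=|D|^{k-3/2}L(k-1,g\otimes\chi_D)/\Omega_g$$
generates the Fitting ideal of the Pontryagin dual of the Bloch--Kato Selmer group of $\rho_g\otimes\chi_D\otimes\Q_\ell/\Z_\ell$.
\end{theorem}

We recall how this follows. The three hypotheses hold for $g\otimes\chi_D$, the second because $1<2k-3<\ell-2$. If the Selmer group $\Sel$ is infinite, the $L$-value is zero by~\cite[Theorem 14.2]{kato}. Otherwise let $T$ be the Galois lattice and $z$ its zeta element. The residual representation has no local invariants at the primes dividing $\ell ND$, so duality gives an exact sequence
$$0\to H^1(\Z[1/\ell],T)\to H^1(\Q_\ell,T)/H^1_f\to\Sel^\vee\to H^2(\Z[1/\ell],T)\to0.$$
The main conjecture implies that the index of $z$ in the first group is the order of the last. Hence $\#\Sel$ is the index of $z$ in the second group. By the explicit reciprocity law~\cite[Theorem 12.5]{kato} and the local computation in~\cite[Theorem 4.1]{bk}, that index is given by the $L$-value divided by the period of the Fontaine--Laffaille lattice (see~\cite[14.16--14.21]{kato}). For $D<0$, this period is $|D|^{-1/2}$ times a number independent of $D$, up to a unit.

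\section{An auxiliary elliptic newform}\label{s:aux}
In Sections~\ref{s:aux}--\ref{s:key} we fix a prime $p$, which may equal $\ell$. The form $F$ satisfies~\eqref{e:hyp} but need not be an eigenform.

\subsection{A Fourier--Jacobi coefficient that is not old}
Elliptic eigenforms of level one and arbitrary weight give only finitely many semisimple representations modulo $\ell$~\cite{joc}. Let $L_1$ be the compositum of their splitting fields with $K(\mu_\ell)$.

Let $m$ be a prime that splits completely in $L_1$. Every eigenvalue of $V_m^*V_m=T_m+\beta_m$ on $J_1$ reduces to $4$. So
$$\phi_m=V_m\psi_m+\phi_m^{\mathrm{new}},\qquad\psi_m=(T_m+\beta_m)^{-1}V_m^*\phi_m,$$
where both $\psi_m\in J_1$ and the new part $\phi_m^{\mathrm{new}}$ have coefficients in $\OO$.

\begin{proposition}\label{p:new}
There are infinitely many such $m$ with $\phi_m^{\mathrm{new}}\not\equiv0$.
\end{proposition}
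\begin{proof}
Suppose not. Then for all large $m$ split in $L_1$ we have $a(S)\equiv\psi_m(D)$ whenever $S$ represents $m$ and has discriminant $D$ prime to $m$.

Choose discriminants $D_1,\dots,D_j$ whose coefficients determine a form in $J_1$ modulo $\varpi$. Let $L_2$ be the compositum of $L_1$ with their ring class fields. A large prime $m$ split in $L_2$ is represented by the principal form of each discriminant $D_i$. Therefore $\psi_m$ is congruent to a form $\psi$ that does not depend on $m$. Let $G$ be the Maass lift of $\psi$, and let $N'$ be the discriminant of $L_2$.

Let $S$ be primitive, of discriminant $D$ prime to $N'$. The ring class field of $D$ is linearly disjoint from $L_2$, since no prime ramifies in both. By Chebotarev's theorem $S$ represents large primes that split in $L_2$. So $a(S)\equiv\psi(D)$, and the coefficient of $F-G$ at $S$ is $\equiv0$.

On the other hand $F-G\not\equiv0$ by~\eqref{e:hyp}. By Lemma~\ref{l:prim}(1) it has a unit coefficient at a primitive form, and this form represents a prime $m'\nmid2\ell$. Lemma~\ref{l:prim}(2), applied to $\phi_{m'}(F-G)$, gives a unit coefficient at a form $[m',1,n]$ of discriminant prime to $N'$. This is a contradiction.
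\end{proof}

\subsection{Description of the residual representation}
Fix $m\ne p$ as in Proposition~\ref{p:new}. Choose a maximal ideal of the Hecke algebra in the support of $\phi_m^{\mathrm{new}}$ modulo $\varpi$. It comes from a newform $g_0$ of level $m$ and root number $-1$, which we may assume has coefficients in $\OO$. Put $\rb=\rb_{g_0}$.

Since $k$ is even, $a_m(g_0)=-m^{k-2}$. Since $m\equiv1\pmod\ell$, both eigenvalues of a Frobenius element at $m$ in $\rb$ are $-1$.

\begin{lemma}\label{l:rb}
The representation $\rb$ is absolutely irreducible and is ramified at $m$.
\end{lemma}
\begin{proof}
If it were reducible, its semisimplification would be a sum of powers of $\omega$. If it were irreducible and unramified at $m$, it would be a twist by a power of $\omega$ of the representation of a level one form, by Ribet's theorem~\cite{rib}. In both cases Frobenius at $m$ would have eigenvalues $1$, as $m$ splits in $L_1$.
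\end{proof}

Let $\varphi\not\equiv0$ be the component of $\phi_m$ at our maximal ideal. By Lemma~\ref{l:prim}(2) it has a unit coefficient at a discriminant prime to $2\ell m$. Let $D_0$ be the associated fundamental discriminant. By~\eqref{e:TJ} there is a polynomial $t_0$ in the $T_q$, $q\nmid\ell m$, such that
\begin{equation}\label{e:D0}
t_0\varphi(D_0,r_0)\not\equiv0\qquad\text{whenever }r_0^2\equiv D_0\pmod{4m}.
\end{equation}
Our task is to pass from $D_0$, over which we have no control, to $-d$.

\section{Taylor--Wiles primes}

\subsection{The Hecke algebras}
Let $Q$ be a finite set of primes $q\ne m$ such that $q\equiv1\pmod\ell$, $\chi(q)=1$, and $\rb(\Fr_q)$ has eigenvalues $2$ and $\frac12$. We also write $Q$ for their product. Let $\Delta_Q$ be the $\ell$-part of $(\Z/Q\Z)^\times$.

Let $\T_Q$ be the local factor at $\rb$ of the $\OO$-algebra generated by the $T_q$, $q\nmid\ell mQ$, on $S_{2k-2}(\Gamma_0(mQ^2))$. It is reduced, and its $\overline\Q_\ell$-points are newforms $g$. The Taylor--Wiles method~\cite{tw,ddt}, in the weights treated in~\cite[\S3]{dfg}, gives the following.

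\smallskip\noindent(T1) $\T_Q$ carries the universal deformation $\rho_Q$ of $\rb$ that has cyclotomic determinant, is unramified outside $\ell mQ$, is unipotent on inertia at $m$, and is Fontaine--Laffaille at $\ell$ with weights in $[2-k,k-1]$. It is a complete intersection, hence Gorenstein.

\smallskip\noindent(T2) At $q\in Q$ the representation $\rho_Q$ is a sum of two characters. Restricting one of them to inertia makes $\T_Q$ an $\OO[\Delta_Q]$-algebra, which is free of rank $\mathrm{rank}_\OO\T_\emptyset$. A point $g$ has level $mQ_g^2$, where $Q_g$ is the product of the $q$ at which its character of $\Delta_Q$ is non-trivial.

\smallskip\noindent(T3) If no non-zero class in $H^1(G_{\{\ell,m\}},\ad\rb(1))$ is locally trivial at all $q\in Q$, then $\T_Q$ is generated over $\OO$ by $\#Q$ elements.
\smallskip

For the freeness in (T2), note that the local deformation problems are smooth at $\ell$ and $m$, and smooth over $\OO[\Delta_Q]$ at $Q$. The usual obstruction count then presents $\T_Q$ over $\OO[\Delta_Q]$ with no more relations than generators. The special fibre $\T_\emptyset/\varpi$ is finite, so $\T_Q$ is flat.

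\subsection{The Selmer module}
Put $W=\rb\otimes\chi$. For a $\T_Q$-module $N$ of finite length, let $\Sel(N)$ be the group of classes in $H^1(\Q,\rho_Q\otimes\chi\otimes N)$ that are unramified outside $\ell$ and define Fontaine--Laffaille extensions at $\ell$. At the primes dividing $dmQ$ the self-dual module $W$ has no invariants, so all local cohomology there vanishes.

The Fontaine--Laffaille category is stable under sums and subquotients, and $H^0(\Q,W)=0$. So the functor $\Sel$ is left exact, and
$$\Sel(N)=\mathrm{Hom}_{\T_Q}(X_Q,N)$$
for a finitely generated $\T_Q$-module $X_Q$. At each point $g$, the dual of the Bloch--Kato Selmer group of $g\otimes\chi$ is a quotient of the specialization of $X_Q$.

The space $\mathcal S=\Sel(\kappa)$ does not depend on $Q$. It is the $\varpi$-torsion of the Bloch--Kato Selmer group of $g_0\otimes\chi$~\cite[Lemma 4.5]{bk}, and its local conditions are self-dual.

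Its dimension $\sigma$ is \emph{even}. Indeed, Flach's alternating pairing~\cite{fla} shows that $\sigma$ has the parity of the Selmer corank. For odd $\ell$ and irreducible residual representation, Nekov\'a\v r~\cite[Theorem B]{nek} proved that this corank has the parity of the order of central vanishing. Finally, the root number of $g_0\otimes\chi$ is $-\chi(-m)=1$.

\subsection{The choice of primes}
Let $\kappa[\epsilon]$ be the ring of dual numbers. We say that a square matrix $B$ over a local $\OO$-algebra $A$ is \emph{transverse} if some $\OO$-algebra map $A\to\kappa[\epsilon]$ takes it to $\epsilon$ times an invertible matrix. This includes the empty matrix, whose determinant is $1$.

\begin{proposition}\label{p:primes}
There is $s\geq1$ such that for every $n\ge1$ there is a set $Q$ of $s$ primes as above, not containing $p$, with the following properties.
\begin{enumerate}
\item Each $q\in Q$ splits completely in $L_n'=L_F(\mu_{\ell^n},\sqrt{-d},\sqrt{D_0})$.
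\item $\T_Q$ is generated over $\OO$ by $s$ elements.
\item $X_Q$ is a quotient of the cokernel of a transverse $\sigma\times\sigma$ matrix $B$.
\item $T_p\in\T_Q$, and there is a transverse matrix $B'$ of size $1$ or $2$ whose determinant is congruent to a polynomial in $T_p$ of degree one over $\OO$.
\end{enumerate}
\end{proposition}

Part (3) says that some first order deformation of $\rb$ obstructs every non-zero Selmer class. We control the obstruction by Frobenius elements in a two-step nilpotent extension, in the spirit of the governing fields used by Smith~\cite{smi}.

\begin{proof}
Choose cocycles $s_1,\dots,s_\sigma$ representing a basis of $\mathcal S$. Let $\h=\ad\rb\oplus W^\sigma$, with the Galois action
$$x\cdot(Y,(w_i))=\bigl({}^xY,(xw_i-{}^xYs_i(x))\bigr).$$
A cocycle with values in $\h$ is the same as a lift of $\rb$ to $\kappa[\epsilon]$ with unchanged determinant, together with lifts of the cocycles $s_i$. Identify $\ad\rb(1)$ with $\Sym^2W$. The Tate dual of $\h$ fits in an exact sequence
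$$0\to\Sym^2W\to\h^*(1)\to W^\sigma\to0.$$
If $x$ acts trivially on $W$, then $x-1$ sends an element above $(w_i)$ to $\sum_is_i(x)w_i\in\Sym^2W$, up to a fixed non-zero constant.

\emph{Step 1.} Let $L_n$ be the compositum of $L_n'$ with the splitting field of $\rb$. Let $H\subset\mathrm{Gal}(L_n/\Q)$ be the normal subgroup generated by the inertia groups above $m$. It acts trivially on $L_n'$. By Lemma~\ref{l:rb} it acts irreducibly on $W$ and is generated by transvections. So it is $SL_2$ of a finite field, by Dickson's theorem.

The groups $H^0$ and $H^1$ of $H$ with values in $W$ or $\Sym^2W$ vanish~\cite[Lemma 2.48]{ddt}. Hence restriction to $G_{L_n}$ is injective on $H^1(\Q,W)$ and on $H^1(\Q,\Sym^2W)$. In particular there is a finite set $\Sigma_0$ of primes not dividing $\ell mpdD_0$ such that $\mathcal S$ injects into $\bigoplus_{u\in\Sigma_0}H^1(\Q_u,W)$. Let $\Sigma$ consist of $\Sigma_0$ and the primes dividing $\ell mpdD_0$, and put $s=1+\dim H^1(G_\Sigma,\h^*(1))$. These choices do not depend on $n$. Fix $x_0\in G_\Q$ whose image lies in $H$ and has eigenvalues $2,\frac12$.

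\emph{Step 2.} Let $\psi\in H^1(G_\Sigma,\h^*(1))$ have image $(t_i)\in H^1(G_\Sigma,W)^\sigma$. Call $\psi$ \emph{exceptional} if $\sum s_i\otimes t_i$ is a non-zero symmetric tensor. We claim that a non-zero $\psi$ that is not exceptional is locally non-trivial at infinitely many primes whose Frobenius in $L_n$ is conjugate to $x_0$.

The coinvariants of $x_0$ in $\Sym^2W$ form a line, and $x_0-1$ is invertible on $W$. Suppose first that all $t_i=0$. Then $\psi$ comes from a cocycle in $\Sym^2W$ whose values on $G_{L_n}$ span this irreducible module. So $\psi(xx_0)$ is non-zero in the coinvariants for some $x\in G_{L_n}$, and Chebotarev's theorem proves the claim.

Otherwise the tensor is not symmetric. The commutator subgroup of $G_{L_n}$ acts trivially on $\h^*(1)$, and for $x,y\in G_{L_n}$ we have, up to the constant above,
$$\psi([x,y])=\sum_i\bigl(s_i(x)t_i(y)-s_i(y)t_i(x)\bigr).$$
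By Step 1 and absolute irreducibility, the image of $G_{L_n}$ in $H^1(G_\Sigma,W)^*\otimes W$ spans this space. The right side is bilinear in the images of $x$ and $y$. At a pair $(\nu\otimes w,\nu'\otimes w)$ it equals $\sum_i(\nu(s_i)\nu'(t_i)-\nu'(s_i)\nu(t_i))w^2$, which is not identically zero. So the values of $\psi$ on the commutator subgroup span $\Sym^2W$. We conclude as before, with $x$ in that subgroup.

Choosing primes one at a time, we obtain a set $Q$ of $s$ primes outside $\Sigma$, satisfying (1), such that every non-zero class that is locally trivial at $Q$ is exceptional. Since $H^1(G_\Sigma,\Sym^2W)$ injects into $H^1(G_\Sigma,\h^*(1))$, none of its non-zero classes is locally trivial at $Q$. Now (T3) gives (2).

\emph{Step 3.} As $\sigma$ is even, there is an invertible alternating matrix $(b_{ij})$ of size $\sigma$. By local duality choose $y_i\in\bigoplus_{u\in\Sigma}H^1(\Q_u,W)$, supported on $\Sigma_0$, with $\sum_u\langle y_i,s_j\rangle_u=b_{ij}$. Let $y$ be the image of $(y_i)$ in $\bigoplus_{u\in\Sigma}H^1(\Q_u,\h)$.

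An exceptional class has $t_i=\sum_ja_{ij}s_j$ with $(a_{ij})$ symmetric, so its pairing with $y$ is $\sum a_{ij}b_{ij}=0$. By Poitou--Tate duality, $y$ comes from $H^1(G_{\Sigma\cup Q},\h)$. We obtain a deformation of $\rb$ that is locally trivial at $\Sigma$, and hence a map $\T_Q\to\kappa[\epsilon]$. We also obtain lifts $\widetilde s_i$ of the $s_i$ that equal $s_i+\epsilon y_i$ at $\Sigma$.

Suppose that $z\in\Sel(\kappa[\epsilon])$ reduces to $\sum c_is_i$. Write $\sum c_i\widetilde s_i-z=\epsilon z'$ with $z'\in H^1(\Q,W)$. Then $z'-\sum c_iy_i$ satisfies the local conditions at $\Sigma$, and $z'$ satisfies them elsewhere. The reciprocity law for $z'$ and $s_j$ gives $\sum_ic_ib_{ij}=0$ for all $j$, so all $c_i=0$.

Thus $\Sel(\kappa[\epsilon])=\epsilon\mathcal S$, which means that $X_Q\otimes\kappa[\epsilon]\simeq\kappa^\sigma$. By Nakayama's lemma $X_Q$ has $\sigma$ generators. We can choose $\sigma$ relations between them whose images form a basis of $\epsilon\kappa^\sigma$. This proves (3).

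\emph{Step 4.} By Step 2 and duality, $H^1(G_{\Sigma\cup Q},\ad\rb)$ surjects onto $\bigoplus_{u\in\Sigma}H^1(\Q_u,\ad\rb)$. So any first order deformation at $p$ allowed by (T1) is induced by a map $\T_Q\to\kappa[\epsilon]$.

Let $p\ne\ell$. We may deform $\rb(\Fr_p)$ to $(1+\epsilon Y)\rb(\Fr_p)$ for any $Y$ of trace zero. If $\rb(\Fr_p)$ is not scalar, choose $Y$ so as to change the trace, and take $B'=T_p-a_p(g_0)$. If it is the reduction of a scalar $x\in\OO^\times$, choose $Y$ invertible and take $B'=\rho_Q(\Fr_p)-x$.

Let $p=\ell$. In a basis adapted to the filtration, the Fontaine--Laffaille module of $\rho_Q$ is described by its divided Frobenius, an invertible matrix $(f_{ij})$ with fixed determinant. We have $T_\ell=f_{11}+\ell^{2k-3}f_{22}$, since this holds at each point $g$. Every first order change of the matrix that preserves its determinant is allowed, and one of them changes $f_{11}$. Take $B'=T_\ell-a_\ell(g_0)$.
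\end{proof}

\section{The Fourier--Jacobi coefficient of index $mQ^2$}\label{s:key}
The aim of this section is the following result, from which Theorems A, B and C will be deduced.

\begin{theorem}\label{t:key}
Let $p$ be a prime and $f\in\OO[X]$ a polynomial with $f\not\equiv0$. There are an integer $M$ prime to $d\ell p$, an integer $r$ with $r^2\equiv-d\pmod{4M}$, and a polynomial $t$ over $\OO$ in the $T_q$, $q\nmid\ell M$, such that
$$tf(T_p)\phi_M(-d,r)\not\equiv0.$$
\end{theorem}

\subsection{Two elements of the Hecke algebra}
Let $Q$ be as in Proposition~\ref{p:primes}, and put $M=mQ^2$. All primes dividing $M$ split in $K$ and in $\Q(\sqrt{D_0})$. So we can choose $r,r_0$ with $r^2\equiv-d$ and $r_0^2\equiv D_0$ modulo $4M$.

Let $\Phi$ be the component of $\phi_M$ at $\rb$. It is the image of $\phi_M$ under a polynomial over $\OO$ in the Hecke operators, and $\T_Q$ acts on it by (J1). By (T1), $\mathrm{Hom}_\OO(\T_Q,\OO)$ has a generator $\tau$ over $\T_Q$. Define $\gamma,\gamma_0\in\T_Q$ by
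\begin{equation}\label{e:gamma}
t\Phi(-d,r)=\tau(\gamma t),\qquad t\Phi(D_0,r_0)=\tau(\gamma_0t)\qquad(t\in\T_Q).
\end{equation}

Write $\Phi=\sum_g\Phi_g$, where $g$ runs over the points of $\T_Q$. By (J1) and (T2), a non-zero $\Phi_g$ is a combination of the forms obtained from $\psi_g$ by applying $U_q$ or $V_q^2$ for each $q\mid Q/Q_g$. Let $x_g$ be the coefficient of the term that involves no $U_q$. The definitions of these operators give
\begin{equation}\label{e:xg}
\Phi_g(D,r')=x_g\psi_g(D,r')\qquad\text{for $D$ prime to }Q.
\end{equation}

\begin{lemma}\label{l:gamma0}
Let $\mathfrak a$ be the augmentation ideal of $\OO[\Delta_Q]$. Then $\gamma_0\notin(\varpi,\mathfrak a)\T_Q$.
\end{lemma}
\begin{proof}
Put $\mathcal N=\sum_{\delta\in\Delta_Q}\delta$ and $P=\prod_{q\in Q}P_q$. Both operators kill $\Phi_g$ when $Q_g\ne1$; for $P$ this is because the eigenvalues of $g$ do not occur in $J_m$. When $Q_g=1$ we have $\mathcal N\Phi_g=|\Delta_Q|\Phi_g$, while Lemma~\ref{l:P} gives
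$$P\Phi_g=\prod_{q\in Q}q^{k-2}(q-1)(T_q+\beta_q)\cdot x_g\psi_g.$$
For $q\in Q$ the image of $T_q$ in the residue field of $\T_\emptyset$ is $\frac52$. So $T_q+\beta_q$ and $T_q-2$ are units of $\T_\emptyset$. Moreover $\prod(q-1)$ is a unit multiple of $|\Delta_Q|$. By~\eqref{e:xg} and the last assertion of Lemma~\ref{l:P}, there are $u,u'\in\T_\emptyset^\times$ with
$$\tau(\gamma_0\mathcal Nt)=utP\Phi(D_0,r_0)\equiv u't\varphi(D_0,r_0)\qquad(t\in\T_Q).$$
The map $\T_Q\to\T_\emptyset$ is onto, so by~\eqref{e:D0} this is a unit for some $t$. Hence $\gamma_0\mathcal N\notin\varpi\T_Q$. Since $\mathfrak a\mathcal N=0$, the lemma follows.
\end{proof}

\begin{lemma}\label{l:ineq}
At every point $g$ of $\T_Q$ we have $2v(\gamma(g))\le v\bigl(\gamma_0(g)^2\det B(g)\bigr)$.
\end{lemma}
\begin{proof}
We may assume that the right side is finite. Write $\tau(t)=\sum_g\tau_gt(g)$; each $\tau_g$ is non-zero. Then $\Phi_g(-d,r)=\tau_g\gamma(g)$ and $\Phi_g(D_0,r_0)=\tau_g\gamma_0(g)$. Theorem~\ref{t:bk} applies to $g$ and both discriminants. From~\eqref{e:xg} and (J2) we get
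$$\gamma(g)^2\mathcal L(g,D_0)=\gamma_0(g)^2\mathcal L(g,-d).$$
Theorem~\ref{t:bk} shows that $\mathcal L(g,D_0)$ is integral. Together with Proposition~\ref{p:primes}(3), it also shows that $\mathcal L(g,-d)$ divides $\det B(g)$.
\end{proof}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem~\ref{t:key}]
For each $n$ choose $Q_n$ by Proposition~\ref{p:primes}. Write $\T_n=\T_{Q_n}$ and
$$\Xi_n=f(T_p)^2\gamma_0^2\det B\in\T_n.$$
It is enough to find $n$ and a point $g$ of $\T_n$ with $v(\Xi_n(g))<2$. For then Lemma~\ref{l:ineq} shows that $f(T_p)\gamma\notin\varpi\T_n$, and~\eqref{e:gamma} gives the theorem.

Put $\mathcal I=\OO[[y_1,\dots,y_s]]$, and map it onto $\OO[\Delta_{Q_n}]$ by sending the $1+y_i$ to generators of the cyclic factors. The kernels tend to zero. By (T2), $\T_n$ is free over $\OO[\Delta_{Q_n}]$ of rank independent of $n$. Choose a basis containing $1$. Lift to $\mathcal I$ the structure constants, and also the coordinates of $\gamma_0$, $T_p$ and the entries of $B,B'$.

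By compactness we may pass to a subsequence along which all these converge. We may also assume that the two maps to $\kappa[\epsilon]$, and the reduction of the polynomial in Proposition~\ref{p:primes}(4), do not vary. The limit is a local $\mathcal I$-algebra $A$, finite and free, with elements $\gamma_0,T_p$ and transverse matrices $B,B'$. Modulo any fixed open ideal of $\mathcal I$, these data agree with those of $\T_n$ for large $n$.

The ring $A$ has dimension $s+1$ and is topologically generated over $\OO$ by $s$ elements. Hence $A/\varpi$ is a power series ring over $\kappa$. We check that each factor of $\Xi=f(T_p)^2\gamma_0^2\det B$ is non-zero in this domain.

For $\gamma_0$ this is Lemma~\ref{l:gamma0}. A map $A/\varpi\to\kappa[\epsilon]$ lifts to a power series ring in one variable, so a transverse matrix has non-zero determinant in $A/\varpi$. This deals with $\det B$. It also shows that $\det B'$ is a non-zero element of the maximal ideal. So $T_p$ is a non-constant power series, and $f(T_p)\ne0$.

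It follows that the norm $N_{A/\mathcal I}(\Xi)$ is not divisible by $\varpi$. Among its monomials with unit coefficient, take the lexicographically least. Substitute $y_i=\zeta_i-1$, where the $\zeta_i$ are roots of unity whose orders are large and rapidly increasing powers of $\ell$. That monomial then has smaller valuation than all other terms, and its valuation is less than $2$.

For large $n$ this substitution is a character of $\Delta_{Q_n}$, and the norm of $\Xi_n$ has the same valuation there. This norm is the product of the integers $\Xi_n(g)$ over the points $g$ above the character. Any one of these points has $v(\Xi_n(g))<2$.
\end{proof}

\section{Fourier coefficients and special value consequences}

\subsection{The choice of conductor}
\begin{lemma}\label{l:c}
In the setting of Theorem~\ref{t:key}, put $\phi=f(T_p)\phi_M$. Then $\phi(-dc^2,cr)\not\equiv0$
\begin{enumerate}
\item for all primes $c$ in a set of positive density, and
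\item for some square-free $c$ prime to $Md\ell p$ that has at most two prime factors, none of them $\equiv\pm1\pmod\ell$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the reduction modulo $\varpi$ of the algebra generated by the $T_q$, $q\nmid\ell M$, on $J_M$. By (J1) there is a continuous class function $\mathcal T:G_\Q\to\mathcal H$ with $\mathcal T(\Fr_q)=T_q$, $\mathcal T(1)=2$ and
\begin{equation}\label{e:pseudo}
\mathcal T(x)\mathcal T(y)=\mathcal T(xy)+\omega(y)^{2k-3}\mathcal T(xy^{-1}).
\end{equation}
So its values span $\mathcal H$, and the function $\Psi(x)=\mathcal T(x)\phi(-d,r)$ is not zero.

The function $\Psi-\phi(-d,r)\chi\omega^{k-2}$ is not zero either, because its value at $1$ is $\phi(-d,r)$. By~\eqref{e:TJ} its value at $\Fr_c$ is $\phi(-dc^2,cr)$. Chebotarev's theorem gives (1).

If $\omega(x)=\pm1$, apply~\eqref{e:pseudo} to $xy^{-1}$ and $y$, where $\omega(y)=2$. This shows that $\mathcal H$ is spanned by the elements $T_{c_1}$ and $T_{c_1}T_{c_2}$, with $c_1\ne c_2$ large primes $\not\equiv\pm1\pmod\ell$. Now (2) follows from~\eqref{e:TJ}.
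\end{proof}

\begin{proof}[Proof of Theorem A]
Take $f=1$ in Lemma~\ref{l:c}(1). The form $[M,cr,n]$ of discriminant $-dc^2$ is primitive when $c\nmid M$.
\end{proof}

\subsection{The tower of ring class groups}
From now on $F$ is an eigenform, with eigenvalues $\lambda,\lambda'$ for $T(p),T'(p)$. Let $S\in\Cl(cp^n)$ with $n\ge1$, and let $S^-$ be its image in $\Cl(cp^{n-1})$. Then $\iota(S)=1$. One of the forms $S[\xi]$ is equivalent to $p^2S^-$, and the others represent the $p$ classes $S^+\in\Cl(cp^{n+1})$ above $S$. Put $\Sigma(S)=a(p^2S^-)+\sum_{S^+}a(S^+)$. Formulas~\eqref{e:T1} and~\eqref{e:T2} become
\begin{equation}\label{e:tower}
\begin{aligned}
\lambda a(S)&=a(pS)+p^{k-2}a(pS^-),\\
\lambda a(pS)&=a(p^2S)+p^{k-2}\Sigma(S)+p^{2k-3}a(S),\\
\lambda'a(S)&=\Sigma(S)+p^{2k-3}a(S^-).
\end{aligned}
\end{equation}
Given $M,r,c$ as in Lemma~\ref{l:c}, let $S_n$ be the form $[M,crp^n,\ast]$ of discriminant $-dc^2p^{2n}$. Then $S_{n+1}^-=S_n$.

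\subsection{The case $p\neq\ell$}
\begin{proof}[Proof of Theorem B]
Define polynomials $C$ and $f$ over $\OO$ by
\begin{gather*}
C(X)=(X+p^{k-2})(pX^3-\lambda'X^2-p^{k-2}\lambda'X+p^{3k-5})+\lambda^2X^2,\\
f(X+p^{2k-3}/X)=C(X)\,C(p^{2k-3}/X).
\end{gather*}
Both are non-zero modulo $\varpi$. Choose $M,r,c$ by Theorem~\ref{t:key} and Lemma~\ref{l:c}(2), and put $\phi=f(T_p)\phi_M$. Our hypotheses imply that all the groups $\Cl(cp^n)$ have order prime to $\ell$.

Call $n$ \emph{degenerate} if $a(S)$ modulo $\varpi$ is constant on the fibres of $\Cl(cp^n)\to\Cl(cp^{n-1})$. We claim that runs of consecutive degenerate integers have bounded length. Suppose they do not.

Put $x_n=a(S_n)$. If $n+1$ is degenerate, then $\Sigma(S_n)\equiv px_{n+1}+a(p^2S_{n-1})$. Away from the ends of a run, the last two equations of~\eqref{e:tower} therefore give
\begin{align*}
a(p^2S_n)&\equiv-px_{n+2}+\lambda'x_{n+1}-p^{2k-3}x_n,\\
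\lambda a(pS_n)&\equiv-px_{n+2}+\lambda'x_{n+1}+p^{k-2}\lambda'x_n-p^{3k-5}x_{n-1}.
\end{align*}
Insert this in $\lambda$ times the first equation. With $X$ denoting the shift $x_n\mapsto x_{n+1}$, we find that $C(X)x_n\equiv0$ on arbitrarily long intervals.

Let $e_n$ be the functional $\psi\mapsto\psi(-dc^2p^{2n},crp^n)$ on forms of index $M$ modulo $\varpi$, so that $x_n\equiv e_n(\phi_M)$. By~\eqref{e:TJ},
\begin{equation}\label{e:rec}
e_n\circ T_p=e_{n+1}+p^{2k-3}e_{n-1}\qquad(n\ge1).
\end{equation}
Hence $e_n(\phi)=0$ on arbitrarily long intervals. The space $Z=\kappa[T_p]\phi$ is finite dimensional, so by~\eqref{e:rec} two consecutive $e_n$ vanish on all of $Z$. As $p\ne\ell$, we can run~\eqref{e:rec} backwards to get $e_0(\phi)=0$. This contradicts the choice of $c$ and proves the claim.

If $n$ is not degenerate, Fourier inversion on $\Cl(cp^n)$ gives a character $\Lambda$ with $n(\Lambda)=n$ for which $R(F,\Lambda)$ is a unit. The same is then true of each conjugate of $\Lambda$ over the fraction field of $\OO$. The group $\Cl(cp^\infty)$ has an open subgroup isomorphic to $\Z_p$, so the order of $\Lambda$ is divisible by $p^{n-n_0}$ for a constant $n_0$. Since $\#\kappa$ topologically generates an open subgroup of $\Z_p^\times$, there are $\gg p^n$ conjugates. We have $\#\Cl(cp^n)\ll p^n$, and the non-degenerate $n$ have bounded gaps. The theorem follows.
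\end{proof}

\subsection{The case $p=\ell$}
\begin{proof}[Proof of Theorem C]
For $S\in\Cl(c\ell^n)$ with $n\geq1$, let $w(S)$ be the column vector with entries $a(S)$, $a(S^-)$, $a(\ell S^-)$, $a(\ell^2S^-)$. By~\eqref{e:tower}, the numbers $a(\ell S)$, $a(\ell^2S)$ and $\Sigma(S)$ are fixed $\OO$-linear combinations of these entries. Hence
$$\sum_{S^+}w(S^+)=\mathcal U\,w(S)$$
for a matrix $\mathcal U\in M_4(\OO)$ that depends only on $F$. Modulo $\varpi$, its first row is $(\lambda',0,0,-1)$. Its other rows vanish modulo $\varpi$, since there are $\ell$ classes $S^+$.

As $\lambda'$ is a unit, $\mathcal U$ has exactly one unit eigenvalue $\alpha$. It has a left eigenvector $u$ with first entry $1$ and $u\equiv(1,0,0,-1/\lambda')$. The rule $\theta_c(S)=\alpha^{-n}u\cdot w(S)$ then defines an $\OO$-valued measure on $\Cl(c\ell^\infty)$. The last three entries of $w(S)$ depend only on $S^-$, so they contribute nothing to $\Lambda(\theta_c)$ when $n(\Lambda)=n\ge1$. This gives the interpolation formula.

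Now take $f(X)=\lambda'X-\lambda^2$ in Theorem~\ref{t:key}. From~\eqref{e:T1} we have $a(\ell^2S_0)\equiv\lambda^2a(S_0)$, and from~\eqref{e:TJ} we have $a(S_1)\equiv T_\ell\phi_M(-dc^2,cr)$. Therefore
$$\alpha\lambda'\theta_c(S_1)\equiv f(T_\ell)\phi_M(-dc^2,cr).$$
By Lemma~\ref{l:c}(1) the right side is a unit for a set of primes $c$ of positive density.
\end{proof}

\section{Further questions}
Three problems are left open by our argument.
\begin{enumerate}
\item Do the theorems hold for the newforms of square-free level considered in~\cite{sah1}, when $K$ satisfies the necessary local conditions?
\item Can one take $c=1$ in Theorems B and C, and obtain all but finitely many characters on every branch?
\item Does a form satisfying~\eqref{e:hyp} always have a unit coefficient at some \emph{fundamental} discriminant?
\end{enumerate}

For the first, the main difficulty is that the deformation problem for the auxiliary form $g_0$ need not be minimal at the primes dividing the level. The ring $A/\varpi$ may then fail to be a domain. The other two seem to need a new idea. The conductor $c$ enters our proof through the Hecke operators that separate the forms $g$, and without them we cannot exclude cancellation between different $g$.

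\begin{thebibliography}{99}
\bibitem{bk} S. Bloch and K. Kato, $L$-functions and Tamagawa numbers of motives, in \emph{The Grothendieck Festschrift I}, Birkh\"auser, 1990.
\bibitem{bd} S. B\"ocherer and S. Das, On Fourier coefficients of elliptic modular forms mod $\ell$ with applications to Siegel modular forms, arXiv:2001.11700.
\bibitem{bru} J. H. Bruinier, Nonvanishing modulo $\ell$ of Fourier coefficients of half-integral weight modular forms, \emph{Duke Math. J.} 98 (1999).
\bibitem{clw} F. Castella, Z. Liu and X. Wan, Kato's main conjecture for nonordinary modular forms, arXiv:2608.29470.
\bibitem{ddt} H. Darmon, F. Diamond and R. Taylor, Fermat's last theorem, in \emph{Current Developments in Mathematics 1995}, International Press.
\bibitem{dfg} F. Diamond, M. Flach and L. Guo, The Tamagawa number conjecture of adjoint motives of modular forms, \emph{Ann. Sci. \'Ecole Norm. Sup.} 37 (2004).
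\bibitem{ez} M. Eichler and D. Zagier, \emph{The theory of Jacobi forms}, Birkh\"auser, 1985.
\bibitem{fla} M. Flach, A generalisation of the Cassels--Tate pairing, \emph{J. Reine Angew. Math.} 412 (1990).
\bibitem{fw} O. Fouquet and X. Wan, The Iwasawa Main Conjecture for universal families of modular motives, arXiv:2107.13726.
\bibitem{fur} M. Furusawa, On $L$-functions for $GSp(4)\times GL(2)$ and their special values, \emph{J. Reine Angew. Math.} 438 (1993).
\bibitem{fm} M. Furusawa and K. Morimoto, On the Gross--Prasad conjecture with its refinement for $(SO(5),SO(2))$ and the generalized B\"ocherer conjecture, arXiv:2205.09503.
\bibitem{gkz} B. Gross, W. Kohnen and D. Zagier, Heegner points and derivatives of $L$-series II, \emph{Math. Ann.} 278 (1987).
\bibitem{hw} J. L. Hafner and L. H. Walling, Explicit action of Hecke operators on Siegel modular forms, \emph{J. Number Theory} 93 (2002).
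\bibitem{hn} M.-L. Hsieh and K. Namikawa, Bessel periods and the non-vanishing of Yoshida lifts modulo a prime, arXiv:1510.00943.
\bibitem{hy} M.-L. Hsieh and S. Yamana, Bessel periods and anticyclotomic $p$-adic spinor $L$-functions, arXiv:1810.03231.
\bibitem{joc} N. Jochnowitz, Congruences between systems of eigenvalues of modular forms, \emph{Trans. Amer. Math. Soc.} 270 (1982).
\bibitem{kato} K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms, \emph{Ast\'erisque} 295 (2004).
\bibitem{katz} N. Katz, A result on modular forms in characteristic $p$, in \emph{Lecture Notes in Math.} 601, Springer, 1977.
\bibitem{ks} W. Kohnen and N.-P. Skoruppa, A certain Dirichlet series attached to Siegel modular forms of degree two, \emph{Invent. Math.} 95 (1989).
\bibitem{nek} J. Nekov\'a\v r, Some consequences of a formula of Mazur and Rubin for arithmetic local constants, \emph{Algebra Number Theory} 7 (2013).
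\bibitem{ppss} B. Paul, A. Pitale, A. Saha and R. Schmidt, An explicit refined Gan--Gross--Prasad identity for Fourier--Jacobi periods of degree 2 Siegel cusp forms, arXiv:2608.26007.
\bibitem{rib} K. Ribet, Report on mod $\ell$ representations of $\mathrm{Gal}(\overline\Q/\Q)$, in \emph{Motives}, Proc. Sympos. Pure Math. 55, Part 2, 1994.
\bibitem{sah1} A. Saha, $L$-functions for holomorphic forms on $GSp(4)\times GL(2)$ and their special values, \emph{Int. Math. Res. Not.} (2009).
\bibitem{sah2} A. Saha, Siegel cusp forms of degree 2 are determined by their fundamental Fourier coefficients, \emph{Math. Ann.} 355 (2013).
\bibitem{ss} A. Saha and R. Schmidt, Yoshida lifts and simultaneous non-vanishing of dihedral twists of modular $L$-functions, \emph{J. London Math. Soc.} 88 (2013).
\bibitem{sz} N.-P. Skoruppa and D. Zagier, Jacobi forms and a certain space of modular forms, \emph{Invent. Math.} 94 (1988).
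\bibitem{smi} A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture, arXiv:1702.02325.
\bibitem{tw} R. Taylor and A. Wiles, Ring-theoretic properties of certain Hecke algebras, \emph{Ann. of Math.} 141 (1995).
\bibitem{vat} V. Vatsal, Special values of anticyclotomic $L$-functions, \emph{Duke Math. J.} 116 (2003).
\bibitem{wei} R. Weissauer, Four dimensional symplectic Galois representations, \emph{Ast\'erisque} 302 (2005).
\bibitem{zag} D. Zagier, Sur la conjecture de Saito--Kurokawa (d'apr\`es H. Maass), in \emph{S\'eminaire de Th\'eorie des Nombres, Paris 1979--80}, Birkh\"auser, 1981.
\end{thebibliography}

\end{document}
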